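\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{problem}{Problem}
\newtheorem{openprob}{Open Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{\textbf{Stable intersection of affine Cantor sets\\ outside a set of zero length}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for almost every choice of its slopes, an affine Cantor set $K$ intersects stably some translate of \emph{every} affine Cantor set $K'$ with $HD(K)+HD(K')>1$. Thus the affine Palis conjecture holds even if only one of the two sets is generic. We also show that the pairs of middle Cantor sets in the mysterious region without stable intersection form a closed set of Hausdorff dimension exactly one, which answers a question of Pourbarat. Both results follow from the fact that the exceptional non-resonant pairs of homogeneous Cantor sets have zero one-dimensional Hausdorff measure, however many parameters there are.
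\end{abstract}

\section{Introduction}

When a homoclinic tangency of a surface diffeomorphism is unfolded, the stable and unstable laminations of a horseshoe cut the line of tangencies in two Cantor sets. Tangencies persist when these sets cannot be separated by a perturbation (see [N] and [PT]). Since
$$K-K'=\{x\in\R\mid K\cap(K'+x)\neq\emptyset\},$$
such a pair also has an interval in its arithmetic difference. Palis conjectured that generically $K-K'$ either has zero measure or contains an interval, and the same question was asked for affine Cantor sets (see [Pa] and [PT]).

We first fix the terminology. A Cantor set is \emph{regular} if it is the maximal invariant set of a mixing, expanding $C^{1+\epsilon}$ Markov map on finitely many disjoint compact intervals. It is \emph{affine} if the map has constant slope on each interval. Two regular Cantor sets are close if their Markov intervals are close and their maps are $C^1$ close, with nearby H\"older exponents and constants. For $0<a<\frac12$, the \emph{middle Cantor set} $C_a$ is the attractor of $x\mapsto ax$ and $x\mapsto ax+1-a$. Its thickness is $\tau(C_a)=a/(1-2a)$.

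\medskip
\textbf{Definition.} Regular Cantor sets $K$ and $K'$ have \emph{stable intersection} if every pair close enough to $(K,K')$ intersects.

\medskip
\textbf{Definition.} A \emph{multiplier} of an affine Cantor set with expanding map $g$ is a number $|(g^n)'(z)|^{-1}$, where $n\ge1$ and $g^n(z)=z$. A pair $(K,K')$ is \emph{non-resonant} if $\log r/\log r'$ is irrational for some multipliers $r$ of $K$ and $r'$ of $K'$. It is \emph{supercritical} if $HD(K)+HD(K')>1$.

\medskip
The following results are known.

I) If $HD(K)+HD(K')<1$, then $K-K'$ has zero measure. If $\tau(K)\tau(K')>1$, then linked translates have stable intersection (see [N] and [PT]).

II) Moreira and Yoccoz proved that an open and dense set of supercritical pairs of regular Cantor sets have stably intersecting translates (see [MY]). This does not apply to affine families.

III) In families of homogeneous Cantor sets, the difference of a typical supercritical pair has positive measure, and the natural measure on it has an $L^q$ density (see [So], [SS] and [Sh2]). Positive measure for all supercritical pairs with a nonlinear $C^2$ member was obtained in [ARW]. These results do not give intervals.

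IV) Takahashi created intervals by perturbing homogeneous Cantor sets, with more freedom of perturbation than the affine conjecture allows (see [Tk]). The affine conjecture is recorded as open in [GLW].

V) Particular affine pairs which fail the thickness tests and have stable intersection were found in [HMP] and [Po]. The example of Pourbarat [Po] lies in the \emph{mysterious region}
$$\Omega:=\{(a,b)\mid HD(C_a)+HD(C_b)>1,\ \ \tau(C_a)\,\tau(C_b)<1\}.$$

This leaves two problems. The first closes the paper [Po], and the second is the strong form of the affine Palis conjecture.

\begin{problem}
Do $C_a$ and $C_b$ have stable intersection on an open and dense subset of $\Omega$?
\end{problem}

\begin{problem}
Do typical supercritical pairs of affine Cantor sets have stably intersecting translates? If so, how large is the exceptional set?
\end{problem}

We answer both affirmatively, in the following stronger forms.

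\begin{itemize}
\item Pairs of homogeneous Cantor sets with $p$ and $q$ branches depend on $p+q-2$ parameters. The non-resonant supercritical pairs, \emph{outside a set of zero one-dimensional Hausdorff measure}, have stable intersections at every relative scale (Theorems 1 and 2).
\item The pairs in $\Omega$ without stable intersection form a relatively closed set of Hausdorff dimension \emph{exactly one} (Theorem 3).
\item For almost every vector of slopes, an affine Cantor set $K$ with these slopes intersects stably a translate of \emph{every} affine Cantor set $K'$ with $HD(K)+HD(K')>1$. Moreover, $K-\lambda K'$ is the closure of its interior for \emph{every} $\lambda\ne0$ (Theorem 4). The set $K'$ may depend on $K$, and may equal $K$.
\end{itemize}

The idea is as follows. If the natural measure on $K-\lambda K'$ oscillates at a point $x$ at scale $\delta$, then the digit sequences responsible for this have probability about $\delta$. If this happens for more than $\delta^{-1}$ separated parameters, then many parameters must share the same sequences. Moving among such parameters, we spread the points of oscillation over a set of almost full dimension. This contradicts an $L^1$ estimate. The number of parameters does not affect the threshold $\delta^{-1}$.

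The paper is organized as follows. In Section 2 we set up the notation and quote two theorems of Shmerkin, which are our main external tools. In Section 3 we study how the sequences over a point move with the parameters. In Section 4 we carry out the argument above and obtain continuous densities. In Section 5 we show that their superlevel sets are recurrent in the sense of [MY], and deduce the results on stable intersection.

\section{Basic definitions}

A \emph{homogeneous} Cantor set with $p\ge2$ branches and ratio $a>0$ is
$$K=\Big\{\sum_{i\ge0}u_{\omega_i}a^i\ \Big|\ \omega_i\in\{1,\dots,p\}\Big\},\qquad 0=u_1<\dots<u_p=1,$$
where the intervals $u_l+a[0,\frac1{1-a}]$ are disjoint. Let $K'$ be another one, with ratio $b$ and digits $0=v_1<\dots<v_q=1$. For $\lambda>0$ put
$$t=(\ln a,u_2,\dots,u_{p-1},\ln b,v_2,\dots,v_{q-1},\ln\lambda)\in\R^d,\qquad d=p+q-1.$$
The first $d-1$ coordinates parametrize the pair $(K,K')$. Let $\omega=((\omega_i),(\omega_i'))$ consist of independent uniformly distributed letters, with law $\PP$, and put
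$$\pi_t(\omega)=\sum_{i\ge0}u_{\omega_i}a^i-\lambda\sum_{i\ge0}v_{\omega'_i}b^i .$$
The law $\mu_t$ of $\pi_t$ has support $K-\lambda K'$.

\medskip
\textbf{Definition.} The pair $(K,K')$ is \emph{good} if there is a locally H\"older function $f$ on $(0,\infty)\times\R$ such that $f(\lambda,\cdot)$ is the density of $\mu_t$ for every $\lambda>0$.

\medskip
Until the end of Section 4 we fix a non-resonant supercritical pair $\Phi_0$ and an interval $\Lambda=[\rho,1/\rho]$, where $\rho>0$ is smaller than both ratios of $\Phi_0$. Let $U_0$ be the set of $t$ with pair $\Phi_0$ and $\lambda\in\Lambda$. By a \emph{neighborhood} we mean the set $U$ of all $t$ with $\lambda\in\Lambda$ and with pair in a small closed ball about $\Phi_0$. We shrink $U$ finitely many times. All estimates are uniform in $t\in U$. The symbol $\log$ and the entropy $H$ refer to base $2$. The \emph{content} of a set is the infimum of $\sum r_i^{3/4}$ over its covers by balls of radii $r_i$.

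\medskip
\textbf{Renormalization.} For $m\ge1$ let $n=n(m)$ and $n'=n'(m)$ be the least non-negative integers with $a^n\le2^{-m}$ and $\lambda b^{n'}\le2^{-m}$. Put $n(0)=n'(0)=0$. The \emph{block} $\omega[m,m')$ consists of the letters $\omega_i$ with $n(m)\le i<n(m')$ and $\omega_i'$ with $n'(m)\le i<n'(m')$. We call $\omega[0,m)$ a \emph{word of level} $m$. For a block $w$, let $\pi_t(w)$ be the corresponding part of the series. Derivatives are taken in $t$, with the lengths of blocks frozen. For a block starting at level $m$,
\begin{equation}\label{der}
|\nabla^i\pi_t(w)|\le C(m+1)^i2^{-m},\qquad i=0,1,2,
\end{equation}
and this persists for parameters in $U$ within distance $1/(m+1)$ of $t$.

Let $R_m$ be the linear map of $\R^d$ which adds $n'\ln b-n\ln a$ to the last coordinate, and put $t_m=R_mt$. Then $t_m$ has the same pair as $t$, its scale $\lambda_m=\lambda b^{n'}a^{-n}$ lies in $\Lambda$, and $\|R_m^{\pm1}\|\le C(m+1)$. If $\omega$ is the word $w$ of level $m$ followed by $\tilde\omega$, and $e\in\R^d$ has first coordinate $\dot a$, then
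\begin{align}
\pi_t(\omega)&=\pi_t(w)+a^n\pi_{t_m}(\tilde\omega),\label{ren}\\
\partial_e\pi_t(\omega)&=\partial_e\pi_t(w)+a^n\,\partial_{R_me}\pi_{t_m}(\tilde\omega)+n\dot a\,\big(\pi_t(\omega)-\pi_t(w)\big).\label{dren}
\end{align}
With suprema over $t\in U$, real $x,z$ and unit vectors $e$, define
$$\alpha(m)=\sup\PP(|\pi_t-x|\le2^{-m}),\qquad
\beta(m)=\sup\PP(|\pi_t-x|\le2^{-m},\ |\partial_e\pi_t-z|\le2^{-m}).$$
Let $\alpha_0,\beta_0$ be the same suprema over $U_0$. For fixed $D$, continuity gives
\begin{equation}\label{cont}
\alpha(D)\le2\alpha_0(D),\qquad \beta(D)\le4\beta_0(D)\qquad\text{if $U$ is small enough.}
\end{equation}

Given a set $E$ of sequences and a word $w$ of level $m$, let $E_w$ be the part of $E$ that begins with $w$. The blocks $\omega[m,m+D)$ with $\omega\in E_w$ are the \emph{successors} of $w$. We bound $\PP(E)$ by multiplying, over $m=0,D,2D,\dots$, bounds for the total probability of the successors.

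\begin{lemma}\label{succ}
Let $E\subset\{|\pi_t-x|\le2^{-k}\}$, $m+D\le k-2\log k$, $|e|=1$ and $r_m=2^{-m}|R_me|$. The successors of a word $w$ of level $m$ have probability at most $C\alpha(D)$, and $\partial_e\pi_t(E_w)$ has diameter at most $Cr_m$. If $\partial_e\pi_t(E_w)$ is covered by $A$ intervals of length $2^{-D}r_m$, the successors have probability at most $CAD\beta(D)$. The constant $C$ does not depend on $D$, nor on shrinking $U$.
\end{lemma}

\begin{proof}
By \eqref{ren}, $\pi_{t_m}(\tilde\omega)$ is constant on $E_w$ up to $O(2^{-D})$. The last term of \eqref{dren} is constant on $E_w$ up to $O(k2^{-k})=O(2^{-D}r_m)$. Hence, with $e'=R_me/|R_me|$,
$$\partial_{e'}\pi_{t_m}(\tilde\omega)=\frac{\partial_e\pi_t(\omega)}{a^n|R_me|}+\text{const}+O(2^{-D})\qquad\text{on }E_w .$$
Changing the letters after level $m+D$ changes $\pi_{t_m}(\tilde\omega)$ by $O(2^{-D})$ and its gradient by $O(D2^{-D})$. The three assertions follow.
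\end{proof}

The next two results are due to Shmerkin. The first is [Sh2, Theorem 1.11], applied to convolutions of two homogeneous self-similar measures as in [Sh2, Sections 1.4 and 7]. That theorem gives $L^r$ dimension one for every $r>1$, uniformly in the scale $\lambda$, and we let $r\to\infty$.

\begin{proposition}\label{shm}
We have $\alpha_0(m)\le2^{-m+o(m)}$.
\end{proposition}

The second is the part of the inverse theorem [Sh2, Theorem 2.1] that we need. Here $\|\cdot\|_2$ is the $\ell^2$ norm.

\begin{proposition}\label{inv}
For every $\e>0$ and $D_0$ there are $D\ge D_0$ and $\e'>0$ such that the following holds for large multiples $k$ of $D$. Let $\mu,\nu$ be probability measures on $2^{-k}\Z/\Z$ with $\|\mu*\nu\|_2\ge2^{-\e'k}\|\mu\|_2$. Then there are sets $B$ and $S\subset\{0,\dots,k/D-1\}$ with
$$\nu(B)\ge2^{-\e k},\qquad D|S|\le\log\|\mu\|_2^{-2}+\e k,$$
such that, after a translation, for each $s\notin S$ the part of $B$ in any dyadic interval of length $2^{-sD}$ lies in one dyadic interval of length $2^{-(s+1)D}$.
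\end{proposition}

\begin{lemma}\label{frost}
For every $\e>0$ there is a neighborhood on which $\alpha(m)\le C_\e2^{-(1-\e)m}$ for all $m$.
\end{lemma}

\begin{proof}
By Proposition \ref{shm} and \eqref{cont}, we can choose $D$ and then $U$ with $C\alpha(D)\le2^{-(1-\e/2)D}$. Multiply the bounds of Lemma \ref{succ}.
\end{proof}

We use two standard Fourier inequalities, for a positive measure $\nu$ on $\R^r$ and a complex measure $\nu'$ on $\R$:
\begin{equation}\label{four}
\begin{gathered}
\nu(\text{cube of side }2^{-m})\le C2^{-rm}\int_{[-2^m,2^m]^r}|\widehat\nu|,\\
\int_{-2^m}^{2^m}|\widehat{\nu'}|^2\le C2^m\,(|\nu'|\times|\nu'|)\{|x-y|\le2^{-m}\}.
\end{gathered}
\end{equation}

Fix an integer $Q$ such that $(1-2/Q)(HD(K)+HD(K'))>1$ at $\Phi_0$. Suppose that in each of the two series we keep only the terms whose indices lie in a fixed periodic set of density at least $1-2/Q$. Up to bounded rescalings, we obtain again a non-resonant supercritical homogeneous pair. So Proposition \ref{shm} and Lemma \ref{frost} apply to such subseries. Following [Sh1], write $\pi_t=\pi_t'+\pi_t''$, where $\pi''_t$ contains the terms with index divisible by $Q$. For each $\e>0$, on a suitable neighborhood,
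\begin{equation}\label{L2}
\int_{-2^m}^{2^m}|\widehat{\nu'}|^2\le C_\e2^{\e m}\qquad\text{whenever $|\nu'|$ is at most the law of $\pi'_t$.}
\end{equation}

\section{Dependence of the fibers on the parameters}

We begin with a form of the Erd\H os--Kahane argument (see [E] and [Ka]). Let $\|\theta\|$ be the distance from $\theta$ to $\Z$.

\begin{lemma}\label{EK}
For $A\ge1$ and $\e>0$ there is $\delta>0$ with the following property for large $m$. Consider a family of real sequences $(\theta_0,\dots,\theta_I)$, $I\le Am$, with $|\theta_{I-1}|,|\theta_I|\le Am$ and $\sum\|\theta_i\|^2\le\delta m$. Suppose that any two of them satisfy
$$|\theta_i-\theta_i'|\le A\big(|\theta_{i+1}-\theta'_{i+1}|+|\theta_{i+2}-\theta'_{i+2}|\big),\qquad 0\le i\le I-2.$$
Then the points $(\theta_0,\theta_1)$ lie in $2^{\e m}$ unit squares.
\end{lemma}

\begin{proof}
Put $h=1/(10A)$. Record $\theta_{I-1}$ and $\theta_I$ to within $h$. Record also the at most $4\delta m/h^2$ indices with $\|\theta_i\|>h/2$, and for these indices record $\theta_i$ modulo one to within $h$. For small $\delta$ there are at most $2^{\e m}$ records. Two sequences with the same record satisfy $\|\theta_i-\theta_i'\|\le h$ for all $i$. Since $2Ah<\frac12$, downward induction gives $|\theta_i-\theta'_i|\le h$.
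\end{proof}

We combine this with the inequality
\begin{equation}\label{cos}
\Big|\frac1p\sum_{l=1}^p\exp(2\pi\sqrt{-1}\,x_l)\Big|\le\exp\Big(-c_p\sum_l\|x_l\|^2\Big)\qquad(x_1=0).
\end{equation}
For a function $\psi$, write $\psi_r(x)=r^{-1}\psi(x/r)$.

\begin{lemma}\label{L1}
There are $c_1>0$ and a neighborhood with the following property. Let $\psi\in C_c^\infty(\R)$ have zero integral and let $j$ be large. For $t$ outside a set of content at most $2^{-j/10}$,
$$\|\mu_t*\psi_r\|_{L^1}\le2^{-c_1j}\qquad\text{for all }r\in[2^{-j},2^{-j}/\rho].$$
\end{lemma}

\begin{proof}
Suppose that the Fourier transform of the law of $\pi''_t$ has modulus at least $2^{-cm}$ at some $\xi\in[2^m,2^{m+1}]$. Consider the sequences $\xi u_la^{Qi}$ and $\xi\lambda v_lb^{Qi}$, $l\ge2$, stopped when $a^{Qi}$, respectively $b^{Qi}$, falls below $2^{-m}$. They satisfy $\theta_i=\theta_{i+1}^2/\theta_{i+2}$. This recurrence is Lipschitz, because the ratios of consecutive terms lie in a compact subinterval of $(0,\infty)$. By \eqref{cos}, Lemma \ref{EK} applies for small $c$, for each of the $O(m^2)$ choices of lengths. Knowing the first two terms of all these sequences up to $O(1)$ determines $t$ up to $O(2^{-m})$. So, for a fixed small $c$ and large $m$, these parameters lie in $2^{m/2}$ balls of radius $2^{-m}$.

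Remove these balls for $j/2\le m\le2j$. For the remaining $t$, split the frequencies at $2^{j/2+1}$ and $2^{2j}$. Using $\widehat\psi(0)=0$ in the first range, \eqref{L2} with $\e=c/4$ in the second, and the decay of $\widehat\psi$ in the third, we get
$$\int|\widehat\mu_t(\xi)\widehat\psi(r\xi)|^2d\xi\le C\big(2^{-j/2}+2^{-cj/2}+2^{-j}\big).$$
The function $\mu_t*\psi_r$ has bounded support, so the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

The next lemma says that every motion of the parameter pulls apart the sequences lying over a given point.

\begin{lemma}\label{beta}
There are $c_0>0$ and a neighborhood on which $\beta(k)\le2^{-(1+c_0)k}$ for large $k$.
\end{lemma}

\begin{proof}
It is enough to prove this for $\beta_0$. Indeed, \eqref{cont} then gives $D$, $U$ and $c>0$ for which the second probability bound of Lemma \ref{succ} is at most $2^{-(1+c)D}$, and we multiply these bounds. So let $t\in U_0$ and $|e|=1$.

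\emph{Step 1: an average bound.} Let $\nu$ be the law of $(\pi_t,\partial_e\pi_t)$, and write $\nu=\nu'*\nu''$ according to $\pi_t=\pi'_t+\pi''_t$. Denote the coordinates of $e$ by $\dot a,\dot u_l,\dot b,\dot v_l,\dot\lambda$, and put $\dot u_p=\dot v_q=0$. The letter $l\ge2$ at index $i$ of the first or second series contributes to $\xi\pi_t+\zeta\partial_e\pi_t$ the amount
$$(\xi u_l+\zeta\dot u_l+i\zeta\dot a\,u_l)\,a^i\qquad\text{or}\qquad-\lambda(\xi v_l+\zeta\dot v_l+\zeta\dot\lambda\,v_l+i\zeta\dot b\,v_l)\,b^i .$$
Along $i\in Q\Z$ these sequences satisfy fixed linear recurrences of order two. Their first two terms, known up to $O(1)$, determine $\xi$ and $\zeta\dot a$ (take $l=p$), and then all the coordinates of $\zeta e$, up to $O(1)$. Apply \eqref{cos} and Lemma \ref{EK} as before. For some $c>0$ and large $D$, we obtain $|\widehat{\nu''}(\xi,\zeta)|\le2^{-cD}$ on $[-2^D,2^D]^2$, unless $\zeta$ lies in a set of measure $2^{D/2}$. We may take $c\le\frac14$.

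For fixed $\zeta$, the function $\widehat{\nu'}(\cdot,\zeta)$ is the transform of a complex measure dominated by the law of $\pi_t'$. Hence \eqref{L2} gives
$$\int_{[-2^D,2^D]^2}|\widehat\nu|^2\le 2^{o(D)}\big(2^{D/2}+2^{(1-2c)D}\big).$$
By \eqref{four}, for large $D$ the difference of two independent samples of $\nu$ falls in any given square of side $2^{-D}$ with probability at most $2^{-(1+c)D}$. This is uniform in $t\in U_0$ and $e$.

\emph{Step 2: a pointwise bound.} Fix a large $D$, and let
$$E=\{|\pi_t-x|\le2^{-k},\ |\partial_e\pi_t-z|\le2^{-k}\}.$$
Consider the $r=\lfloor(k-2\log k)/D\rfloor$ blocks $\omega[m,m+D)$, $m=0,D,\dots$. To such a block $w$, shifted to the origin, attach the point $F_m(w)=(\pi_{t_m}(w),\partial_{e'}\pi_{t_m}(w))$, where $e'=R_me/|R_me|$. By the proof of Lemma \ref{succ}, the points attached to two successors of the same word are within $CD2^{-D}$ of each other.

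Call $w$ \emph{heavy} if the law of $F_m$ gives mass more than $2^{-(1+c/2)D}$ to the ball of this radius about $F_m(w)$, and \emph{light} otherwise. By Step 1 and Markov's inequality, a block is heavy with probability at most $2^{-cD/3}$. The light successors of a word have total probability at most $2^{-(1+c/2)D}$. All its successors have probability at most $C\alpha_0(D)\le2^{-(1-c/8)D}$. Therefore the part of $E$ with at least $r/2$ light blocks has probability at most
$$2^r\,2^{-(1+3c/16)rD}.$$

For the other part, choose $R$ so that every block has at most $R$ letters in each series. For residues $g,g'$ modulo $Q$, let $G_{g,g'}$ consist of the indices $i$ of the first series with $\lfloor i/R\rfloor\equiv g$ or $g+1$, and those of the second series with $\lfloor i/R\rfloor\equiv g'$ or $g'+1$. Every block lies in some $G_{g,g'}$. If $r/2$ blocks are heavy, then some $G_{g,g'}$ contains $r/(2Q^2)$ heavy blocks. This event depends only on the letters in $G_{g,g'}$, and has probability at most $2^r2^{-cDr/(6Q^2)}$ by independence. Given these letters, Proposition \ref{shm} for the complementary subseries bounds the probability of $E$ by $2^{-k+o(k)}$.

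If $D>12Q^2/c$, both parts of $E$ have probability at most $2^{-(1+c')k}$ for some $c'>0$ and large $k$.
\end{proof}

We draw two consequences. The first is a separation estimate in the spirit of [H].

\begin{lemma}\label{sep}
There is an integer $C_0\ge2$ such that, for large $\ell$ and for $t$ outside a set of content at most $2^{-\ell}$,
$$\sup_x\PP\big(|\pi_t(\omega[0,\ell))-x|\le2^{-C_0\ell}\big)\le2^{-(1+c_0/2)\ell}.$$
\end{lemma}

\begin{proof}
Suppose that the bound fails for $t$ and $x$. The words involved have probability more than $C\ell\beta(\ell)$, so their gradients do not all lie within $2^{-\ell}$ of an affine hyperplane. Choose among them $w_0,\dots,w_d$ so that each gradient has distance at least $2^{-\ell}$ from the affine span of the previous ones. The map $G(t)=(\pi_t(w_i)-\pi_t(w_0))_{i=1}^d$ has bounded $C^2$ norm, and
$$|G(t)|\le C2^{-C_0\ell},\qquad\|DG(t)^{-1}\|\le C2^{d\ell}.$$
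By Taylor's formula, two parameters which satisfy these bounds for the same $G$, and are within $C^{-1}2^{-d\ell}$ of each other, are within $C2^{(d-C_0)\ell}$ of each other. There are $2^{O(\ell)}$ choices of the words. So the exceptional parameters lie in $2^{C'\ell}$ balls of radius $C2^{(d-C_0)\ell}$, with $C'$ independent of $C_0$. Take $C_0$ large.
\end{proof}

The second is a flattening estimate. The inverse theorem is used in a similar way for uniformly perfect measures in [RS].

\begin{lemma}\label{flat}
For every $\gamma\in(0,1)$ there are an integer $J$ and a neighborhood with the following property for large $k$. Let $\omega^1,\dots,\omega^{2J}$ be independent with law $\PP$, and let $e_l\in\R^d$ satisfy $0<r\le|e_l|\le1$. Then, for all $x_1,\dots,x_{2J}$ and $z$,
$$\PP\Big(|\pi_t(\omega^l)-x_l|\le2^{-k}\text{ for all }l,\ \ \Big|\sum_l\partial_{e_l}\pi_t(\omega^l)-z\Big|\le2^{-k}\Big)\le r^{-1}2^{-(2J+1-\gamma)k}.$$
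\end{lemma}

\begin{proof}
For $|e|=1$ and $E=\{|\pi_t-x|\le2^{-k}\}$, let $V$ be the image of $2^k\PP|_E$ under $\partial_e\pi_t$. By \eqref{four}, H\"older's inequality and the substitutions $\xi\mapsto|e_l|\xi$, it suffices to prove that
\begin{equation}\label{mom}
\int_{-2^k}^{2^k}|\widehat V|^{2J}\le C2^{3\gamma k/4}.
\end{equation}
Put $c=c_0\gamma/100$. By Lemmas \ref{frost} and \ref{beta}, we may choose $U$ and a large $D_0$ so that, for blocks of length $D'\ge D_0/5$, the two probability bounds of Lemma \ref{succ} (with bounded $A$) are at most $2^{-(1-c)D'}$ and $2^{-(1+c_0/2)D'}$. Take $D$ and $\e'$ from Proposition \ref{inv} with $\e=\min(c,\gamma)/4$, and put $D'=\lfloor D/4\rfloor$. At the cost of a constant factor we may assume that $D$ divides $k$.

Let $B$ have the last property stated in Proposition \ref{inv}, with $D|S|\le(1-\gamma/4)k$. Let $\widetilde B\subset\R$ be the periodic lift of $B+[0,2^{-k})$. We claim that
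\begin{equation}\label{VB}
V(\widetilde B)\le2^{-ck}.
\end{equation}
We apply Lemma \ref{succ} to $E'=E\cap\{\partial_e\pi_t\in\widetilde B\}$, with blocks of length $D'$. We have $r_0=1$ and $\log(r_m/r_{m+D'})=D'+O(\log D')$. For $s\notin S$, let $m$ be the first multiple of $D'$ with $r_m\le2^{-sD}$. Then $r_m\ge2^{-sD-D/2}$ and $m=sD+O(\log k)$, and different $s$ give different $m$. Apart from $O(\log k)$ values of $s$, Lemma \ref{succ} applies at level $m$. It shows that $\partial_e\pi_t(E'_w)$ has diameter at most $C2^{-sD}$. This set lies in $\widetilde B$, so it is covered by boundedly many intervals of length $2^{-(s+1)D}\le2^{-D'}r_m$. Thus the better probability bound holds at $\gamma k/(4D)-O(\log k)$ levels, and
$$\log\PP(E')\le-k+ck-c_0\gamma k/40+O(\log k).$$
This proves \eqref{VB}.

Take $J>1+1/\e'+1/c$. If the mass $|V|$ is at most $2^{-ck/2}$, then \eqref{mom} is trivial. Otherwise let $\nu$ be the image of $V/|V|$ in $2^{-k}\Z/\Z$ under rounding down. By \eqref{VB}, $\nu(B)<2^{-\e k}$ for every $B$ as above. So Proposition \ref{inv} gives $\|\mu*\nu\|_2<2^{-\e'k}\|\mu\|_2$ whenever $\|\mu\|_2^2>2^{-(1-\gamma/2)k}$. Applying this to the convolution powers of $\nu$, we get $\|\nu^{*J}\|_2^2\le2^{-(1-\gamma/2)k}$. By \eqref{four}, the integral in \eqref{mom} is at most $C|V|^{2J}2^{\gamma k/2}$. Finally, by Lemma \ref{frost} we can shrink $U$ so that $|V|\le2^{\gamma k/(8J)}$.
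\end{proof}

\section{Construction of continuous densities}

\begin{theorem}\label{main}
For all $p,q\ge2$, the non-resonant supercritical pairs of homogeneous Cantor sets which are not good lie in a countable union of sets of Hausdorff dimension less than one.
\end{theorem}

\noindent\textbf{Proof.} We work near $\Phi_0$. Choose the constants in the following order. Put
$$\kappa=\frac{c_0}{4C_0},\qquad\vartheta=\frac{\kappa}{4d},\qquad\gamma=\frac{c_1\kappa}{40d},$$
where we may assume $c_0,c_1<1$. Take $J$ from Lemma \ref{flat}, then an integer $L\ge4J(1+1/\gamma)/\vartheta$, and then a multiple $N$ of $2C_0$ with
\begin{equation}\label{N}
N>\frac{256d}{\kappa^2}+\frac{32dL}{\kappa\vartheta\gamma}.
\end{equation}
Last, take $\e>0$ very small and shrink $U$ as in Lemma \ref{frost}. Let $k$ be large, and put
$$M=Nk,\qquad\ell=\frac{M}{2C_0},\qquad j=\Big\lfloor\frac{\kappa k}{8d}\Big\rfloor .$$
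Below, the constant in $O(\e k)$ may depend on all the earlier choices, but not on $\e$. Such a term absorbs $O(\log M)$ and $\log C_\e$.

Fix a probability density $\varphi\in C_c^\infty(\R)$ and put $\psi=\varphi_{2^{-N}}-\varphi$. Let $\mathcal E_k$ be the set of $t\in U$ such that $t_{M-j}$ is exceptional in Lemma \ref{L1}, or $t_{M/2-\ell}$ is exceptional in Lemma \ref{sep} at level $\ell'=\ell-\lceil\log(1/\rho)\rceil$. For $m\le M$, the map $t\mapsto t_m$ is given by $O(M^2)$ linear maps whose inverses have norm $O(M)$. So the contents of the sets $\mathcal E_k$ are summable. The main part of the proof is the following count.

\begin{lemma}\label{count}
For large $k$, let $T\subset U\setminus\mathcal E_k$ be a $2^{-M/2}$-separated set such that $\|\mu_t*\psi_{2^{-M}}\|_\infty\ge2^{-\e M}$ for all $t\in T$. Then $|T|\le2^{(1-\kappa)M/2}$.
\end{lemma}

\begin{proof}
Suppose not. Losing a factor polynomial in $M$, we may assume that $n(ik)$ and $n'(ik)$ are constant on $T$ for $0\le i\le N$. Then the blocks $\omega[ik,(i+1)k)$ range over a set which does not depend on $t$. Write its cardinality as $2^{S_i+k}$.

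\medskip
\emph{Step 1: a random sequence over a point of oscillation.} For $0\le i\le N$ put
$$g_i(t,y)=2^{-ik}\,\EE\,\psi_{2^{-M}}\big(y-\pi_t(\omega[ik,\infty))\big).$$
This function vanishes for $|y|>C2^{-ik}$, and $|g_i|\le C_\e2^{\e M}$ by Lemma \ref{frost}. Moreover,
$$g_i(t,y)=2^k\,\EE\,g_{i+1}\big(t,y-\pi_t(w)\big),\qquad w=\omega[ik,(i+1)k).$$
Put $\theta_i=2^{-\e M-2i\e k}$, and suppose that $|g_i(t,y)|\ge\theta_i$. The blocks which give a nonzero term have probability at most $C_\e2^{-(1-\e)k}$. So the terms with $|g_{i+1}|<\theta_{i+1}$ contribute at most $\theta_i/2$. Therefore the blocks with $|g_{i+1}(t,y-\pi_t(w))|\ge\theta_{i+1}$ have probability at least $2^{-k-O(\e k)}$.

For each $t\in T$ fix $y_0=y_0(t)$ with $|g_0(t,y_0)|\ge\theta_0$. Choose $t$ uniformly from $T$. Given $y_i$, choose $w_i$ uniformly among the blocks just described, and put $y_{i+1}=y_i-\pi_t(w_i)$. Then $|g_i(t,y_i)|\ge\theta_i$ and $|y_i|\le C2^{-ik}$ for all $i$, and
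\begin{equation}\label{fat}
H(w_i\mid t,w_0,\dots,w_{i-1})\ge S_i-O(\e k).
\end{equation}
Let $\tau_i$ be the dyadic cube of side $2^{-(M-ik)}$ containing $t$. Let $Y_i$ and $Y_i^-$ be the dyadic intervals of lengths $2^{-M}$ and $2^{-(M-k)}$ containing $y_i$. In formulas we identify a dyadic cell with its lower corner. Define the fine and coarse states
$$Z_i=(\tau_i,Y_i),\qquad\Gamma_i=(\tau_{i+1},Y_i^-).$$
Note that $Z_i$ determines $\Gamma_i$.

\medskip
\emph{Step 2: points of oscillation are sparse.} Fix $i<N$ and a value $\tau$ of $\tau_i$. Let $\mathcal Y(\tau)$ be the set of values of $Y_i$ which occur together with $\tau$. We claim that
\begin{equation}\label{sparse}
\#\big(\mathcal Y(\tau)\cap I\big)\le2^{(1-c_1)j+O(\e k)}\qquad\text{for every interval $I$ of length }2^{j-M}.
\end{equation}
For $t\in T$, split $\omega[ik,\infty)$ at level $M-j$. The convolution of $\psi_{2^{-M}}$ with the law of the second part is supported in an interval of length $C2^{j-M}$. Its $L^1$ norm is unchanged by rescaling (a fact also exploited in [ARW]), so it is at most $2^{-c_1j}$ because $t\notin\mathcal E_k$. Lemma \ref{frost}, applied to the first part, gives
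$$\int_{3I}|g_i(t,y)|\,dy\le2^{j-M-c_1j+O(\e k)}.$$
By \eqref{der} and Lemma \ref{frost}, the value of $g_i$ changes by less than $\frac12 2^{-3\e M}\le\theta_i/2$ when $y$ moves by at most $2^{-M-5\e M}$ and $t$ moves in a cube of side $2^{-(M-ik)-5\e M}$. Cover $\tau$ by $2^{O(\e k)}$ such cubes, and choose a point $t^\circ\in T$ in each cube that meets $T$. Every value of $Y_i$ arising from this cube contains an interval of length $2^{-M-O(\e k)}$ on which $|g_i(t^\circ,\cdot)|\ge\theta_i/2$. Comparing with the integral proves \eqref{sparse}.

\medskip
\emph{Step 3: the sequence does not determine the parameter.} Put
$$w^-=(w_0,\dots,w_{N/2-1}),\qquad w^+=(w_{N/2},\dots,w_{N-1}).$$
Let $\bar w$ be the part of $w^-$ between the levels $M/2-\ell$ and $M/2$. It begins with a word of level $\ell'$ for $t_{M/2-\ell}$. Condition on $t$ and on the blocks before $\bar w$. By \eqref{fat}, the entropy of $\bar w$ is within $\ell+O(\e k)$ of that of a uniform block. Since $t\notin\mathcal E_k$, a given value of $Y_{N/2}$ is compatible with a proportion at most $C2^{-(1+c_0/2)\ell}$ of all blocks. Hence
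$$H(Y_{N/2}\mid t)\ge c_0\ell/2-O(\e k)=\kappa M-O(\e k).$$
Given $t$, the cell $Y_{N/2}$ is a function of $w^-$. It is also determined by $w^+$ up to $O(1)$ choices, since $|y_N|\le C2^{-M}$. So the mutual information satisfies $I(w^+;w^-\mid t)\ge\kappa M-O(\e k)$. Together with \eqref{fat}, this gives
$$I(t;w^+)=H(w^+)-H(w^+\mid t,w^-)-I(w^+;w^-\mid t)\le M/2-\kappa M+O(\e k).$$
On the other hand, $H(\tau_{N/2})\ge(1-\kappa)M/2-O(\e k)$ by our assumption on $|T|$. Therefore
\begin{equation}\label{left}
H(\tau_{N/2}\mid w^+)\ge\kappa M/2-O(\e k).
\end{equation}

\emph{Step 4: choice of a level.} Put $h_i=H(Y_i\mid\tau_i,Y_i^-)\in[0,k]$, and for $N/2\le i\le N-3$ put
$$\sigma_i=H(\tau_i\mid\Gamma_i)\in[0,dk],\qquad\eta_i=\sigma_i-H(\tau_i\mid\Gamma_i,w_i,Y_{i+1})\ge0 .$$
By \eqref{der}, $(\tau_{i+1},w^+)$ determines $Y_i^-$ up to $O(M)$ choices. So $\sigma_i\ge H(\tau_i\mid\tau_{i+1},w^+)-O(\log M)$. Since $H(\tau_{N-2})\le2dk+O(1)$, the chain rule and \eqref{left} give $\sum\sigma_i\ge\frac38\kappa Nk$. Thus at least $\kappa N/(8d)$ indices satisfy $\sigma_i\ge\kappa k/2$.

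For each value of $\Gamma_i$ fix $t^*\in T\cap\tau_{i+1}$. By \eqref{der} and $i\le N-3$, the block $w_i$ belongs to
\begin{equation}\label{W}
W(\Gamma_i)=\{w\mid\ |\pi_{t^*}(w)-Y_i^-|\le C2^{-(i+1)k}\},\qquad|W(\Gamma_i)|\le2^{S_i+O(\e k)},
\end{equation}
where the bound comes from Lemma \ref{frost}. By \eqref{fat}, $H(w_i\mid Z_i)\ge S_i-O(\e k)$. Hence $I(w_i;Z_i\mid\Gamma_i)=O(\e k)$.

Again by \eqref{der}, $(\tau_i,w_i,Y_{i+1})$ determines $Y_i$, and $(\Gamma_i,w_i)$ determines $Y_{i+1}^-$, each up to $O(M)$ choices. Since $H(Z_i\mid\Gamma_i)=\sigma_i+h_i$, we get
\begin{align*}
H(\tau_i,Y_{i+1}\mid\Gamma_i,w_i)&\ge H(Z_i\mid\Gamma_i,w_i)-O(\log M)\ge\sigma_i+h_i-O(\e k),\\
H(Y_{i+1}\mid\Gamma_i,w_i)&\le h_{i+1}+O(\log M).
\end{align*}
Subtracting gives $\eta_i\le h_{i+1}-h_i+O(\e k)$. The sum telescopes, so $\sum\eta_i\le2k$. We can therefore fix an index $i$ with
\begin{equation}\label{level}
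\sigma_i\ge\frac{\kappa k}2,\qquad\eta_i\le\frac{16dk}{\kappa N}\le\frac{\kappa k}{16}.
\end{equation}
From now on we drop the subscript $i$, and write $Y'=Y_{i+1}$ and $m=ik$.

\medskip
\emph{Step 5: resampling.} We use conditionally independent copies, as in the entropy theory of sumsets [Ta]. Let $Z^0$ have the law of $Z$, and let $\Gamma$ be its coarse state. For $l=1,\dots,L$, draw $(w^l,Y'^l)$ from the law of $(w,Y')$ given $Z=Z^{l-1}$. Then draw $Z^l=(\tau^l,Y^l)$ from the law of $Z$ given $(\Gamma,w^l,Y'^l)$. Each draw uses fresh randomness. All the $Z^l$ have the same coarse state, and both $(Z^{l-1},w^l,Y'^l)$ and $(Z^l,w^l,Y'^l)$ have the law of $(Z,w,Y')$.

By the chain rule,
$$H(w^1,\tau^1,\dots,w^L,\tau^L\mid Z^0)\ge L\big(H(w\mid Z)+\sigma-\eta\big),\qquad H(\tau^1,\dots,\tau^L\mid Z^0)\le L\sigma .$$
So, with $\mathcal F=(Z^0,\tau^1,\dots,\tau^L)$,
\begin{equation}\label{lower}
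H(w^1,\dots,w^L\mid\mathcal F)\ge LS-L\eta-O(\e k).
\end{equation}

Put $\Delta_l=\tau^l-\tau^{l-1}$, so that $|\Delta_l|\le C2^{k-(M-m)}$. Call the step $l$ \emph{long} if $|\Delta_l|\ge2^{j-(M-m)}$. Then
$$\tfrac7{16}\kappa k\le\sigma-\eta\le H(\tau^l\mid\tau^{l-1},\Gamma)\le O(1)+dj+dk\,\mathrm{Prob}(l\text{ is long}).$$
So each step is long with probability at least $\vartheta$. Let $\mathcal G$ be the event that at least $\vartheta L/2$ steps are long. It is determined by $\mathcal F$ and has probability at least $\vartheta/2$.

\medskip
\emph{Step 6: counting the blocks.} Fix a value of $\mathcal F$. By \eqref{W}, there are at most $2^{LS+O(\e k)}$ possible tuples $(w^1,\dots,w^L)$. We show that on $\mathcal G$ there are far fewer.

Expand $\pi_t(w^l)$ about $t^*$. By \eqref{der} and $i\le N-3$, the quadratic term is at most $CM^22^{-m}2^{-2(M-m-k)}\le2^{-M}$. Both $Z^{l-1}$ and $Z^l$ are compatible with $(w^l,Y'^l)$, so
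$$Y^l-Y^{l-1}=\partial_{\Delta_l}\pi_{t^*}(w^l)+O(M2^{-M}).$$
Now renormalize $t^*$ at level $m$. Put $t'=R_mt^*$ and $e_l=2^{M-k}a^nR_m\Delta_l$. Then $|e_l|\le CM$, and $|e_l|\ge2^{j-k}/(CM)$ for long steps. Shift $w^l$ to the origin and extend it arbitrarily to an infinite sequence $\omega^l$. By \eqref{W},
\begin{equation}\label{c1}
|\pi_{t'}(\omega^l)-x'|\le C2^{-k},\qquad\text{where }x'=a^{-n}Y^-.
\end{equation}
Apply \eqref{dren} to the block $w^l$ with $e=\Delta_l$. By \eqref{W}, its last term is determined by $\mathcal F$ up to $O(M2^{-M})$. Summing over $l$, we get
\begin{equation}\label{c2}
2^{M-k}Y^L=z+\sum_{l=1}^L\partial_{e_l}\pi_{t'}(\omega^l)+O(M^22^{-k}),\qquad Y^L\in\mathcal Y(\tau^L),
\end{equation}
where $z$ is determined by $\mathcal F$.

On $\mathcal G$, by the choice of $L$, there are $2J$ indices $l$ for which $|e_l|$ lies in one interval $[r,2^{\gamma k}r]$, with $r\ge2^{j-k}/(CM)$. Fix the blocks, and their extensions, at the other $L-2J$ indices. The right side of \eqref{c2} then stays in an interval of length $C2^{\gamma k}r\ge2^{j-k}$. By \eqref{sparse}, this interval contains at most
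$$r\,2^{k+\gamma k-c_1j+O(\e k)}$$
points of $2^{M-k}\mathcal Y(\tau^L)$. For each of these points apply Lemma \ref{flat}, after dividing the vectors $e_l$ by $CM$ and cutting the error intervals into polynomially many pieces. The proportion of all $2J$-tuples of blocks which satisfy \eqref{c1} and \eqref{c2} for this point is at most $r^{-1}2^{-(2J+1-\gamma)k+O(\e k)}$. Since $c_1j=5\gamma k-O(1)$, the total proportion is at most $2^{-2Jk-3\gamma k+O(\e k)}$.

Thus on $\mathcal G$ there are at most $2^{LS-3\gamma k+O(\e k)}$ possible tuples, and
$$H(w^1,\dots,w^L\mid\mathcal F)\le LS-\vartheta\gamma k+O(\e k).$$
By \eqref{N} and \eqref{level} we have $L\eta\le\vartheta\gamma k/2$. So this contradicts \eqref{lower} if $\e$ is small enough. The lemma is proved.
\end{proof}

We return to the theorem. Let $\mathcal B_k$ be the set of pairs near $\Phi_0$ such that $\|\mu_t*\psi_{2^{-M}}\|_\infty\ge2^{-\e M}$ for \emph{some} $\lambda\in\Lambda$. By Lemma \ref{count}, it is covered by the projection of $\mathcal E_k$ and $2^{(1-\kappa)M/2}$ balls of radius $2^{-M/2}$. Hence $\limsup\mathcal B_k$ has Hausdorff dimension at most $\max(\frac34,1-\kappa)$.

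Take a pair outside this set. For large $k$, the difference
$$\mu_t*\varphi_{2^{-N(k+1)}}-\mu_t*\varphi_{2^{-Nk}}=\mu_t*\psi_{2^{-M}}$$
is bounded by $2^{-\e M}$ on $\Lambda\times\R$, and it is $C2^{2M}$-Lipschitz in $(\lambda,x)$. So $\mu_t*\varphi_{2^{-Nk}}$ converges uniformly to a H\"older function on $\Lambda\times\R$, which gives the density of $\mu_t$ for each $\lambda\in\Lambda$.

Finally, let $\rho$ run through a sequence tending to zero. For each $\rho$, countably many of the neighborhoods above cover all the non-resonant supercritical pairs with ratios larger than $\rho$. The theorem follows. $\Box$

\section{Recurrent sets and stable intersections}

For a homogeneous pair, the point $(\lambda,x)\in(0,\infty)\times\R$ stands for the relative configuration $(K,\lambda K'+x)$. A word $w$ with lengths $n,n'$ acts on configurations by the renormalization operator
$$T_w(\lambda,x)=\big(\lambda b^{n'}a^{-n},\ a^{-n}(x-\pi_t(w))\big).$$
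Following [MY], a compact set is \emph{recurrent} if each of its points is sent to its interior by one of these operators. In [Po] such a set is built by hand. Here it is read off from the density.

\begin{proposition}\label{rec}
If $(K,K')$ is good and $f(\lambda_0,x_0)>0$, then $K$ and $\lambda_0K'+x_0$ have stable intersection.
\end{proposition}

\begin{proof}
Take $\rho<\min(a,b)$ with $\lambda_0\in\Lambda=[\rho,1/\rho]$. Take $R$ such that $f(\lambda,\cdot)$ vanishes outside $[-R,R]$ for $\lambda\in\Lambda$. Choose $0<\delta<\min\{f(\lambda_0,x_0),1/(8R)\}$ and put
$$\mathcal L=\{\rho/2\le\lambda\le2/\rho,\ f\ge\delta\},\qquad\mathcal L'=\{\lambda\in\Lambda,\ f\ge1/(8R)\}.$$
Both sets are compact, and the interior of $\mathcal L$ contains $\mathcal L'$ and $(\lambda_0,x_0)$.

Let $(\lambda,x)\in\mathcal L$, let $w$ be a random word of a large level $m$, and write $T_w(\lambda,x)=(\lambda_m,x_w)$. Then $\lambda_m\in\Lambda$. By \eqref{ren} and continuity,
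\begin{equation}\label{eig}
f(\lambda,x+a^nh)=a^{-n}\,\EE f(\lambda_m,x_w+h)\qquad\text{for all }h.
\end{equation}
Fix $m$ so large that, throughout $\mathcal L$, the left side is at most $2f(\lambda,x)$ for $|h|\le2R$. Integrating over these $h$ gives
$$a^{-n}\,\PP(|x_w|\le R)\le8Rf(\lambda,x).$$
Now \eqref{eig} with $h=0$ shows that $f(\lambda_m,x_w)\ge1/(8R)$ for some $w$. Thus each point of $\mathcal L$ is sent into $\mathcal L'$ by a word of bounded length, and $\mathcal L$ is recurrent.

Stability follows as in [MY, Subsection 2.3]; we recall the argument. For a perturbation of $C^1$ size $\epsilon$, the logarithm of the derivative of any composition of inverse branches oscillates by at most $C\sum_i\min(\epsilon,\varrho^i)$, for some $\varrho<1$. This tends to zero with $\epsilon$. So inside every cylinder of a perturbed set, the subcylinders of bounded depth have nearly the same relative positions as in the affine set. To a pair of perturbed cylinders attach the point $(\lambda,x)$ such that an increasing affine map sends their convex hulls to those of $K$ and $\lambda K'+x$. If this point lies in $\mathcal L$, then some pair of proper subcylinders gives a point close to $\mathcal L'$, hence again in $\mathcal L$. We start from the whole perturbed sets, whose point is close to $(\lambda_0,x_0)$. This gives nested pairs of cylinders whose diameters and mutual distances tend to zero. So the perturbed sets intersect.
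\end{proof}

Let $I_s(K,K')$ be the set of $x$ for which $K$ and $K'+x$ have stable intersection. It is an open subset of $\R$ contained in $K-K'$.

\begin{theorem}\label{hom}
For all $p,q\ge2$ there is a set $\mathcal X_{p,q}\subset\R^{p+q-2}$ of zero one-dimensional Hausdorff measure with the following property. If $(K,K')\notin\mathcal X_{p,q}$ is a non-resonant supercritical homogeneous pair, then $I_s(K,\lambda K')$ is dense in $K-\lambda K'$ for every $\lambda\neq0$.
\end{theorem}

\begin{proof}
For a good pair and $\lambda>0$, the set $\{x\mid f(\lambda,x)>0\}$ is dense in the support $K-\lambda K'$ of $\mu_t$. So the assertion for $\lambda>0$ follows from Theorem \ref{main} and Proposition \ref{rec}. For $\lambda<0$ we reflect $K'$, which is an isometry of the parameter space.
\end{proof}

We can now solve Problem 1. No translation of the two sets is needed.

\begin{theorem}\label{mid}
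The set of $(a,b)\in\Omega$ for which $C_a$ and $C_b$ do not have stable intersection is closed in $\Omega$ and has Hausdorff dimension exactly one. Its non-resonant part has zero one-dimensional Hausdorff measure. In particular, stable intersection holds on an open and dense subset of $\Omega$ of full measure.
\end{theorem}

\begin{proof}
The set is closed by the definition of stability. Let $K=C_a/(1-a)$ and $K'=C_b/(1-b)$, and suppose that this pair is non-resonant and good. We show that $K$ and $\lambda K'$ have stable intersection for every $\lambda>0$.

With probability $\frac14$, the two series $\sum u_{\omega_i}a^i$ and $\sum v_{\omega'_i}b^i$ both lie in $[1,2]$. Hence $\int_{1/4}^4\PP(|\pi_t|\le r)\,d\lambda\ge r/4$ for small $r$, and so $\int_{1/4}^4f(\lambda,0)\,d\lambda>0$. Thus $f(\cdot,0)$ is positive on an open interval. Given $\lambda>0$, the irrationality of $\log a/\log b$ provides $n,n'\ge0$ with $\lambda b^{n'}a^{-n}$ in this interval. By Proposition \ref{rec}, the leftmost cylinders $a^nK$ and $\lambda b^{n'}K'$ have stable intersection. Therefore $K$ and $\lambda K'$ have it too.

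By Theorem \ref{main}, the exceptional set is contained in the union of a set of zero length and the countably many curves $a^n=b^{n'}$. So its dimension is at most one. It contains the segment $\frac14<a=b<\frac13$ of $\Omega$. Indeed, there $C_a-C_a$ has dimension $\log3/\log(1/a)<1$, so arbitrarily small translations separate the two sets.
\end{proof}

A set of zero length projects to a null set on each coordinate axis. This is why only one of the two Cantor sets has to be generic.

\begin{theorem}\label{aff}
There is a Lebesgue null set $\mathcal N\subset(0,1)$ with the following property. Let $(K,K')$ be a non-resonant supercritical pair of affine Cantor sets such that no multiplier of $K$ lies in $\mathcal N$. Then $I_s(K,\lambda K')$ is dense in $K-\lambda K'$ for every $\lambda\ne0$, and so $K-\lambda K'$ is the closure of its interior. In particular, this conclusion holds:

{\rm i)} for any fixed Markov transitions and almost every vector of slopes, for every affine $K$ with these slopes and every affine $K'$ with $HD(K)+HD(K')>1$;

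{\rm ii)} for almost every $a$, for $K=C_a$ and every affine $K'$ such that $(C_a,K')$ is non-resonant and supercritical.
\end{theorem}

\begin{proof}
Let $\mathcal N$ be the set of first ratios $a$ of the pairs in $\bigcup_{p,q}\mathcal X_{p,q}$. It is a null set. We pass to homogeneous subsets, as in [PS].

Let $r,r'$ be multipliers of $K,K'$ with $\log r/\log r'$ irrational. Take a Markov interval of $K$ which contains a periodic point with multiplier $r$, and consider the inverse branches of length $n$ which send this interval into itself. Their images are disjoint. The sum of their contraction rates to the power $HD(K)$ is a diagonal entry of the $n$-th power of a primitive matrix of spectral radius one. So this sum is bounded below for large $n$. The branches have only polynomially many different derivatives. Hence at least $n^{-C}|c_n|^{-HD(K)}$ of them have the same derivative $c_n$.

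Compositions of two of these branches generate an affine copy of a homogeneous Cantor set with ratio $c_n^2$. Composing also twice with the branch of the periodic point, we get one with ratio $c_n^2r^2$. Both sets lie in $K$, their ratios are multipliers of $K$, and their dimensions tend to $HD(K)$. Do the same for $K'$. For large $n$ the four resulting pairs are supercritical. At least one of them is non-resonant, since otherwise $\log r/\log r'$ would be rational. Its first ratio is not in $\mathcal N$, so Theorem \ref{hom} applies to it.

Every cylinder of $K$, and every cylinder of $K'$, contains a copy of the corresponding homogeneous set under an inverse branch. A small perturbation of $K$ and $K'$ induces a small perturbation of these copies. Theorem \ref{hom} holds for all nonzero scales, so $I_s(K,\lambda K')$ meets $P-\lambda P'$ for all cylinders $P\subset K$ and $P'\subset K'$. This proves density.

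For i), the multipliers of $K$ are among countably many non-constant monomials in the reciprocals of the absolute slopes. For almost every vector of slopes they all avoid $\mathcal N$. By mixing, the transition graph has two simple cycles with different sets of vertices. For almost every vector of slopes, the logarithms of their multipliers have irrational ratio. Then $(K,K')$ is non-resonant for every $K'$. For ii), note that for almost every $a$ no power of $a$ lies in $\mathcal N$.
\end{proof}

The exceptional sets of zero length cannot be omitted, as the non-resonant point $(\frac13,\frac14)\in\Omega$ shows. The obstruction is the one behind the singular convolutions of [NPS]. It is also familiar from the problem of Erd\H os on sums of distinct powers of $3$ and $4$ (see [HM]).

\begin{proposition}
No affine image of $C_{1/4}$ has stable intersection with $C_{1/3}$.
\end{proposition}

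\begin{proof}
Put $A=\frac12C_{1/3}$ and $B=\frac13C_{1/4}$. Then $3^nA\subset\Z+[0,\frac12]$ and $4^{n'}B\subset\Z+[0,\frac13]$. Since $\frac12+\frac13<1$, the set $A-\lambda B$ contains no interval of length $3^{-n}$ when $\lambda=\pm4^{n'}3^{-n}$. These values of $\lambda$, with $n$ larger than any given number, are dense in $\R$. So the condition $x\in A-\lambda B$ holds on no open set of points $(\lambda,x)$.
\end{proof}

Our argument counts parameters and does not decide any prescribed pair. It also does not show that the non-resonant exceptions have dimension zero. We end with these questions.

\begin{openprob}
Do the non-resonant pairs in $\Omega$ without stable intersection form a set of Hausdorff dimension zero? Does $C_{1/3}-C_{1/4}$ contain an interval?
\end{openprob}

\section*{References}
\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

[ARW] A. Algom, F. Rodriguez Hertz, Z. Wang, \textit{Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.

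[E] P. Erd\H os, \textit{On the smoothness properties of a family of Bernoulli convolutions}, Amer. J. Math. {\bf 62} (1940), 180--186.

[GLW] A. Gorodetski, A. Luna, W. Wood, \textit{On sums of ``small'' Cantor sets}, arXiv:2610.17005.

[H] M. Hochman, \textit{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. {\bf 180} (2014), 773--822.

[HM] M. F. Hasler, G. Melfi, \textit{On sums of distinct powers of 3 and 4}, Combinatorics and Number Theory {\bf 13} (2024), no.~2.

[HMP] B. Honary, C. G. Moreira, M. Pourbarat, \textit{Stable intersections of affine Cantor sets}, Bull. Braz. Math. Soc. {\bf 36} (2005), 363--378.

[Ka] J.-P. Kahane, \textit{Sur la distribution de certaines s\'eries al\'eatoires}, M\'em. Soc. Math. France {\bf 25} (1971), 119--122.

[MY] C. G. Moreira, J.-C. Yoccoz, \textit{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. {\bf 154} (2001), 45--96.

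[N] S. Newhouse, \textit{Nondensity of Axiom A(a) on $S^2$}, Proc. Sympos. Pure Math. {\bf 14} (1970), 191--202.

[NPS] F. Nazarov, Y. Peres, P. Shmerkin, \textit{Convolutions of Cantor measures without resonance}, Israel J. Math. {\bf 187} (2012), 93--116.

[Pa] J. Palis, \textit{Homoclinic orbits, hyperbolic dynamics and dimension of Cantor sets}, Contemp. Math. {\bf 58} (1987), 203--216.

[Po] M. Pourbarat, \textit{Stable intersection of middle-$\alpha$ Cantor sets}, arXiv:1306.5879.

[PS] Y. Peres, P. Shmerkin, \textit{Resonance between Cantor sets}, Ergodic Theory Dynam. Systems {\bf 29} (2009), 201--221.

[PT] J. Palis, F. Takens, \textit{Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge Univ. Press, 1993.

[RS] E. Rossi, P. Shmerkin, \textit{On measures that improve $L^q$ dimension under convolution}, Rev. Mat. Iberoam. {\bf 36} (2020), 2217--2236.

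[Sh1] P. Shmerkin, \textit{On the exceptional set for absolute continuity of Bernoulli convolutions}, Geom. Funct. Anal. {\bf 24} (2014), 946--958.

[Sh2] P. Shmerkin, \textit{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. {\bf 189} (2019), 319--391.

[So] B. Solomyak, \textit{On the measure of arithmetic sums of Cantor sets}, Indag. Math. {\bf 8} (1997), 133--141.

[SS] P. Shmerkin, B. Solomyak, \textit{Absolute continuity of self-similar measures, their projections and convolutions}, Trans. Amer. Math. Soc. {\bf 368} (2016), 5125--5151.

[Ta] T. Tao, \textit{Sumset and inverse sumset theory for Shannon entropy}, Combin. Probab. Comput. {\bf 19} (2010), 603--639.

[Tk] Y. Takahashi, \textit{Sums of two homogeneous Cantor sets}, Trans. Amer. Math. Soc. {\bf 372} (2019), 1817--1832.

\end{document}
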